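# Non-uniqueness for the normalized $p$-Poisson equation with smooth data

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge2$ and every $p\in(1,\infty)$ with $p\ne2$, we construct distinct functions $u,v\in C_c^\infty(\mathbb R^n)$ with $\Delta_p^Nu=\Delta_p^Nv\in C_c^\infty(\mathbb R^n)$. Thus uniqueness and the comparison principle fail for the normalized $p$-Poisson equation in every domain. More generally, a homogeneous quasilinear elliptic operator has unique smooth solutions for all smooth right-hand sides if and only if it is in divergence form. We also show that the values of tug-of-war with noise and a smooth running payoff need not converge as the step size tends to zero.

## 1. Introduction

Throughout, $n\ge2$ and $1<p<\infty$. The normalized $p$-Laplacian
$$\Delta_p^Nu=\Delta u+(p-2)|Du|^{-2}\langle D^2u\,Du,Du\rangle$$
is uniformly elliptic. Its only singularity is a bounded discontinuity at $Du=0$. The problem
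$$-\Delta_p^Nu=f\ \text{ in }\Omega,\qquad u=g\ \text{ on }\partial\Omega\tag{1.1}$$
is the continuum model for tug-of-war with noise and running payoff $f$ [PS, MPR].

Its regularity theory is well developed. Hölder gradient estimates were proved by Jin and Silvestre [JS] for the homogeneous flow, by Attouchi, Parviainen and Ruosteenoja [APR] for (1.1), and by Attouchi and Parviainen [AP] for
$$\partial_tu-\Delta_p^Nu=f.\tag{1.2}$$
Lee and Yun [LY] recently bounded $\partial_tu$ when $f=0$. We address the more basic question of whether (1.1) determines its solution.

### Previous results

- Viscosity solutions of (1.1) are unique if $f\equiv0$, by Juutinen, Lindqvist and Manfredi [JLM], and if $f>0$ or $f<0$, by Kawohl, Manfredi and Parviainen [KMP]. For $f\equiv0$ and for $f>0$, the game values converge in regular domains [PS, MPR, R].
- For the operators $|Du|^\gamma\Delta_p^Nu$, which include the model operator $|Du|^\gamma\Delta u$ of [IS], comparison is known for strictly ordered right-hand sides; see Birindelli and Demengel [BD]. In the variational case $\gamma=p-2$, uniqueness holds for all continuous $f$, by Julin and Juutinen [JJ].
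- For the degenerate operator $\Delta_\infty^N$, Peres, Schramm, Sheffield and Wilson [PSSW] gave a counterexample with a sign-changing Lipschitz $f$. Armstrong and Smart [AS] proved generic uniqueness for that operator.
- For linear uniformly elliptic equations with measurable coefficients, Nadirashvili [N] and Safonov [S] proved non-uniqueness when $n\ge3$. Such linear examples cannot have two classical solutions.

To my knowledge, uniqueness for (1.1) with sign-changing $f$ has remained open for every finite $p\ne2$.

### New results

**Theorem 1.** *Let $p\ne2$, and let $\Omega\subset\mathbb R^n$ be open and nonempty.*

*(a) For every $\phi\in C_c(\Omega)$ and $\delta>0$ there are $u,v,f\in C_c^\infty(\Omega)$ with*
$$-\Delta_p^Nu=-\Delta_p^Nv=f,\qquad \|u\|_{C^1}<\delta,\qquad\|v-\phi\|_\infty<\delta .$$

*(b) There is $f\in C_c^\infty(\Omega)$ for which $-\Delta_p^Nu=f$ has uncountably many solutions in $C_c^\infty(\Omega)$.*

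So the difference of two solutions with the same data can have essentially any shape. In particular, the flow (1.2) with a smooth time-independent source and zero lateral data can have uncountably many equilibria. The strong comparison principle also fails for (1.2): if $u\ne v$ in (a), then $u$ and $v+\max(u-v)$ are distinct ordered solutions that touch at an interior point.

Theorem 1 is a case of a general classification. Let $A$ be a smooth map from $\mathbb R^n\setminus\{0\}$ to the positive definite symmetric matrices. Assume that $A(t\xi)=t^\gamma A(\xi)$ for $t>0$, where $\gamma>-1$. For smooth $u$, put
$$G[u]=\operatorname{tr}\big(A(Du)D^2u\big)\ \text{ where }Du\ne0,\qquad G[u]=0\ \text{ where }Du=0 .$$
Call a smooth function $u$ **tame** if all its derivatives of positive order vanish at every critical point, and $G[u]$ is smooth.

All solutions in Theorem 1 are tame, so the result does not depend on how the operator is interpreted at $Du=0$. Indeed, a test function touching a tame $u$ from above at a critical point has a nonnegative Hessian there, and one touching from below has a nonpositive Hessian. Hence $u$ is a viscosity solution with right-hand side $G[u]$. This holds in the usual sense for $\gamma\ge0$, and in the sense of [BD] for $\gamma<0$.

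Say that $G$ is **in divergence form** if $A=\operatorname{sym}DJ$ for a smooth map $J:\mathbb R^n\setminus\{0\}\to\mathbb R^n$. This means that $G[u]=\operatorname{div}J(Du)$ where $Du\ne0$.

**Theorem 2.**

*(i) Suppose $G$ is in divergence form and $\Omega$ is bounded. If $u,v\in C(\overline\Omega)$ are tame in $\Omega$, $G[u]=G[v]$, and $u=v$ on $\partial\Omega$, then $u=v$.*

*(ii) If $G$ is not in divergence form, both conclusions of Theorem 1 hold for $G$, with tame solutions.*

*For $G[u]=|Du|^\gamma\Delta_p^Nu$, case (i) occurs exactly when $\gamma=p-2$.*

In particular, uniqueness fails for $|Du|^\gamma\Delta u=f$ for every $\gamma>-1$ other than $0$.

Our last result concerns the game of [MPR, R]. Let $p>2$, let $\Omega$ be a bounded domain, and set
$$\alpha=\frac{p-2}{n+p},\qquad\beta=\frac{n+2}{n+p},\qquad\kappa=\frac{\varepsilon^2}{2(n+p)} .$$
At a position $x_k\in\Omega$, Player II pays Player I the amount $\kappa f(x_k)$. Then, with probability $\alpha/2$ each, Player I or Player II chooses $x_{k+1}\in B_\varepsilon(x_k)$. With probability $\beta$, the point $x_{k+1}$ is uniformly distributed in that ball. The game stops on leaving $\Omega$, with terminal payoff zero. Let $u_\varepsilon^-\le u_\varepsilon^+$ be its lower and upper values.

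**Theorem 3.** *For every $p>2$, every bounded domain $\Omega$ and every $x_0\in\Omega$, there is $f\in C_c^\infty(\Omega)$ such that*
$$\liminf_{\varepsilon\to0}u_\varepsilon^+(x_0)<\limsup_{\varepsilon\to0}u_\varepsilon^-(x_0).$$

### Method

Without divergence structure, there is a bump $\varphi$ with $\int G[\varphi]\ne0$. A fine array $u$ of such bumps is small in $C^1$, yet $G[u]$ can have any prescribed local averages. A function $v$ with a much larger gradient responds, to leading order, only to these averages.

We repeat this at finer and finer scales as $Dv$ decays to zero. To obtain an exact solution, we let the bump heights depend on the unknown $v$. This produces a coercive zeroth order term, which localizes the problem.

The use of oscillations at infinitely many scales is in the spirit of [N, S]. We use the standard linear theory in [GT]: classical solvability of the Dirichlet problem (Theorem 6.14), interior Schauder theory (Theorems 6.2, 6.17 and 9.19), and interior $W^{2,q}$ estimates (Theorem 9.11).

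## 2. Bumps with nonzero mean

The construction needs one hypothesis:

**(B)** There is a tame $\varphi\in C_c^\infty(\mathbb R^n)$ with $\int G[\varphi]\,dx\ne0$.

Let $\sigma(r)=\exp\big(-1/((r-1)(2-r))\big)$ on $(1,2)$, and let $\sigma=0$ elsewhere. Put
$$\varphi_0(x)=\int_{|x|}^\infty\sigma(r)\,dr .$$
This function is tame for every $A$. Indeed, on $1<|x|<2$, the function $G[\varphi_0]$ is $\sigma^{1+\gamma}$ times a function whose derivatives blow up at most polynomially at the boundary.

For $G[u]=|Du|^\gamma\Delta_p^Nu$ we have
$$G[\varphi_0]=-\frac{p-1}{1+\gamma}(\sigma^{1+\gamma})'-\frac{n-1}{r}\sigma^{1+\gamma}.$$
Integration by parts gives
$$\int G[\varphi_0]\,dx=(n-1)|\mathbb S^{n-1}|\,\frac{p-2-\gamma}{1+\gamma}\int_1^2\sigma^{1+\gamma}r^{n-2}\,dr.\tag{2.1}$$
So (B) holds for these operators whenever $\gamma\ne p-2$. In Section 4 we prove (B) for every $G$ that is not in divergence form.

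Assume (B). The function $-\varphi(-x)$ is also tame, and the corresponding integral has the opposite sign. After dilating and multiplying by positive constants, we obtain tame functions $\varphi_\pm$ with
$$\operatorname{supp}\varphi_\pm\subset(-\tfrac12,\tfrac12)^n,\qquad\int G[\varphi_\pm]\,dx=\pm1 .$$
For a cube $Q$ with centre $x_Q$ and side $r$, and for $c\in\mathbb R$, define
$$u_{Q,c}(x)=r\,(|c|r)^{1/(1+\gamma)}\,\varphi_{\operatorname{sgn}c}\Big(\frac{x-x_Q}{r}\Big),\qquad u_{Q,0}=0.\tag{2.2}$$
By homogeneity,
$$G[u_{Q,c}](x)=|c|\,G[\varphi_{\operatorname{sgn}c}]\Big(\frac{x-x_Q}{r}\Big).\tag{2.3}$$
This function has mean $c$ on $Q$, is bounded by $C|c|$, and depends continuously on $c$.

## 3. The construction

### Shells

Let $m\in C^\infty(\mathbb R^n)$ and $a<b$. Suppose that $\{a\le m\le b\}$ is compact and that $Dm\ne0$ on it. Fix $\eta>0$. On the shell $S=\{a<m<b\}$ define
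$$d=(m-a)(b-m),\quad\ell=c_0d^2,\quad\omega=e^{-\eta/d},\quad W=\omega\ell,\quad\rho=\omega^{1+\gamma}/\ell .$$
Extend these functions by zero outside $S$. Set
$$v_0=H(m),\qquad H(t)=\int_{(-\infty,t)\cap(a,b)}e^{-\eta/((s-a)(b-s))}\,ds .$$
Then $Dv_0=\omega\,Dm$. Here $\ell$ is the local length scale, $\omega$ is the size of $Dv_0$, and $\rho$ bounds the size of $G[v_0]$.

Since $d$ is Lipschitz, we can fix $c_0>0$ so small that $\ell\le1$ and the following holds for every $x\in S$:
$$B_{2\ell(x)}(x)\subset S,\quad\text{and on this ball}\quad\tfrac12\le\frac{\ell}{\ell(x)}\le2,\quad C^{-1}\le\frac{\omega}{\omega(x)}\le C.\tag{3.1}$$
Every product of real powers $g=\omega^i\ell^j$ satisfies, in $S$,
$$|D^kg|\le C_k\,g\,\ell^{-k}.\tag{3.2}$$
If $i>0$, then $g$ vanishes at $\partial S$ faster than every power of the distance.

**Proposition 4.** *Assume (B). Let $\tau\in\{0,1\}$ and $\delta>0$. There are tame $u,v\in C^\infty(\mathbb R^n)$, with $u=0$ and $v=v_0$ outside $S$, such that*
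$$G[u]=G[v]+\tau\rho,\qquad\|u\|_{C^1}+\|v-v_0\|_{C^1}<\delta .$$
*Moreover, in $S$, for all $k\ge1$ and $\vartheta>0$,*
$$|Dv|\ge c\,\omega,\qquad|D^ku|+|D^kv|\le C_k\,\omega\ell^{1-k},\qquad\ell|D^2u|\le\vartheta\omega+C_\vartheta|Du|.\tag{3.3}$$

The case $\tau=1$ is needed only for Theorem 3.

*Proof.* We use a small parameter $\mu\in(0,1/4)$. In Steps 1–4, constants do not depend on $\mu$.

**Step 1: replacing a function by bumps.** Consider the maximal half-open dyadic cubes $Q\subset S$ with $\operatorname{diam}Q\le\mu\inf_Q\ell$. By maximality and (3.1),
$$\tfrac14\mu\ell(x)\le\operatorname{diam}Q\le\mu\ell(x)\qquad(x\in Q).\tag{3.4}$$
These cubes form a locally finite partition of $S$. For $F\in C(S)$, let $F_Q$ be its mean on $Q$, and put
$$\Pi F=\sum_QG[u_{Q,F_Q}]=G\Big[\sum_Qu_{Q,F_Q}\Big].$$
The second equality holds because the supports are disjoint. The function $\Pi F-F$ has mean zero on each cube. If $|F|\le C\rho$, then $|\Pi F|\le C'\rho$.

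**Step 2: a fixed point formulation.** For a function $z$ on $S$ and $x\in S$, write
$$z^x(y)=\frac{z(x+\ell(x)y)}{W(x)},\qquad\|z\|_{1,\theta}=\sup_{x\in S}\|z^x\|_{C^{1,\theta}(\overline B_1)} .$$
By (3.1), replacing $B_1$ with $B_{1/2}$ gives an equivalent norm. Fix $0<\delta_0<\frac14\min\{\delta,\min_{\overline S}|Dm|\}$, and let
$$\mathcal X=\{\psi\in C^1(S):\|\psi\|_{1,1/2}\le\delta_0\}.$$
This set is convex, and it is compact for locally uniform $C^1$ convergence. Its elements satisfy $|\psi|\le\delta_0W$ and $|D\psi|\le\delta_0\omega$.

For $\psi\in\mathcal X$, the vector $Dm+D\psi/\omega$ stays in a fixed compact subset of $\mathbb R^n\setminus\{0\}$. Hence the matrices
$$A_\psi=A(Dm+D\psi/\omega)$$
are uniformly elliptic. The functions $A_\psi(x+\ell(x)\,\cdot)$ are bounded in $C^{0,1/2}(\overline B_1)$, uniformly in $x$ and $\psi$.

Define
$$L_\psi z=\ell^2\operatorname{tr}(A_\psi D^2z)-Kz .$$
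By (3.2), we can fix $K>0$ so large that
$$L_\psi W\le-W\qquad\text{for all }\psi\in\mathcal X.\tag{3.5}$$
Set
$$F_\psi=\omega^\gamma\big(\operatorname{tr}(A_\psi D^2v_0)+K\ell^{-2}\psi\big)+\tau\rho,\qquad E_\psi=\ell^2\omega^{-\gamma}(\Pi F_\psi-F_\psi).$$
These functions are locally Hölder continuous, with $|F_\psi|\le C\rho$ and $|E_\psi|\le CW$.

If $\psi\in\mathcal X$ is $C^2$, homogeneity gives
$$G[v_0+\psi]+\tau\rho=\omega^\gamma\ell^{-2}L_\psi\psi+F_\psi .$$
Consequently,
$$L_\psi\psi=E_\psi\quad\Longrightarrow\quad G[v_0+\psi]+\tau\rho=\Pi F_\psi.\tag{3.6}$$

**Step 3: the linear problem.** Given $\psi\in\mathcal X$, solve $L_\psi z=E_\psi$ with zero boundary values on the smooth sets $\{a+1/j<m<b-1/j\}$. By (3.5) and the maximum principle, these solutions satisfy $|z|\le CW$. By Schauder estimates, a subsequence converges to a solution $z\in C^2(S)$ with the same bound. By the maximum principle, $z$ is the only solution tending to zero at $\partial S$. Write $z=\mathcal T\psi$.

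The interior $W^{2,4n}$ estimate and the Sobolev embedding give
$$\sup_{x\in S}\|z^x\|_{W^{2,4n}(B_{1/2})}+\|z\|_{1,3/4}\le C.\tag{3.7}$$
If $\psi_j\to\psi$ in $\mathcal X$, then $A_{\psi_j}\to A_\psi$ and $E_{\psi_j}\to E_\psi$ locally uniformly. By (3.7) and uniqueness, $\mathcal T\psi_j\to\mathcal T\psi$ locally in $C^1$. Thus $\mathcal T$ is continuous.

**Step 4: $\mathcal T$ maps $\mathcal X$ into itself for small $\mu$.** We claim that
$$\sup_{\psi\in\mathcal X}\ \sup_S\frac{|\mathcal T\psi|}{W}\longrightarrow0\qquad\text{as }\mu\to0.\tag{3.8}$$
Suppose not. Then there are $\mu_j\to0$, functions $\psi_j\in\mathcal X$ with corresponding solutions $z_j$, and points $x_j\in S$ such that
$$\sup_S\frac{|z_j|}{W}\to\theta>0,\qquad\frac{|z_j(x_j)|}{W(x_j)}\to\theta .$$
The functions $Z_j=z_j^{x_j}$ solve
$$\operatorname{tr}(\widetilde A_jD^2Z_j)-KZ_j=E_{\psi_j}^{x_j},\qquad\widetilde A_j(y)=\frac{(\ell^2A_{\psi_j})(x_j+\ell(x_j)y)}{\ell(x_j)^2}.$$
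The right-hand side is a product of two uniformly bounded factors. The first is the rescaling of $\ell^2\omega^{-\gamma}$, divided by its value at $x_j$. It is uniformly Lipschitz by (3.2). The second is the rescaling of $(\Pi F_{\psi_j}-F_{\psi_j})/\rho(x_j)$. It has mean zero on each cube of a partition of mesh $O(\mu_j)$. Hence the right-hand side tends weakly to zero.

Along a subsequence, on $B_{1/2}$:

- $\widetilde A_j$ converges uniformly to a uniformly elliptic $A_\infty\in C^{0,1/2}$;
- $W^{x_j}$ converges in $C^2$ to a function $W_\infty$ with $W_\infty(0)=1$;
- $Z_j$ converges to a function $Z$, in $C^1$ and weakly in $W^{2,4n}$.

Put $L_\infty=\operatorname{tr}(A_\infty D^2\,\cdot\,)-K$. Then $L_\infty Z=0$, so $Z$ is $C^2$. Also $L_\infty W_\infty\le-W_\infty$, $|Z|\le\theta W_\infty$ and $|Z(0)|=\theta$.

For one choice of sign, $\theta W_\infty\pm Z$ therefore attains the minimum value zero at the origin. There $L_\infty(\theta W_\infty\pm Z)\ge0$. But the same quantity is at most $-\theta$. This contradiction proves (3.8).

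Interpolating between (3.7) and (3.8), we get $\|\mathcal T\psi\|_{1,1/2}\le\delta_0$ for all $\psi\in\mathcal X$ when $\mu$ is small. The Schauder–Tychonoff theorem now gives a fixed point $\psi=\mathcal T\psi$.

**Step 5: smoothness.** In $S$, define
$$v=v_0+\psi,\qquad u=\sum_Qu_{Q,(F_\psi)_Q}.$$
By (3.6), $G[u]=G[v]+\tau\rho$ in $S$. The choice of $\delta_0$ gives $|Dv|\ge c\,\omega$ and $\|\psi\|_{C^1}<\delta/2$.

From (2.2), (2.3), (3.4) and $|F_\psi|\le C\rho$, we obtain for all $k\ge0$
$$|D^ku|\le C_k\,\mu^{1/(1+\gamma)}\omega\,(\mu\ell)^{1-k},\qquad|D^kG[u]|\le C_k\,\rho\,(\mu\ell)^{-k}.\tag{3.9}$$
Fix $\mu$ so small that also $\|u\|_{C^1}<\delta/2$. From now on constants may depend on $\mu$. The right-hand sides in (3.9) vanish to infinite order at $\partial S$. Thus $u$, extended by zero, is smooth and tame.

For $x\in S$, the function $V=(v-v_0(x))^x$ solves
$$G[V](y)=\frac{(G[u]-\tau\rho)(x+\ell(x)y)}{\rho(x)}\qquad\text{in }B_1 .$$
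Uniformly in $x$, the function $V$ is bounded in $C^{1,1/2}$, its gradient is bounded away from zero, and the right-hand side is bounded in every $C^k$. Repeated Schauder estimates give $|D^kV(0)|\le C_k$. Hence
$$|D^kv|+|D^k\psi|\le C_k\,\omega\ell^{1-k}\qquad(k\ge1).$$
So $\psi$ extends smoothly by zero. All derivatives of $v$ of positive order vanish outside $S$, and $G[v]=G[u]-\tau\rho$ is smooth on $\mathbb R^n$. Thus $v$ is tame.

Finally, $D^2\varphi_\pm=0$ wherever $D\varphi_\pm=0$. By compactness, $|D^2\varphi_\pm|\le\vartheta+C_\vartheta|D\varphi_\pm|$ for every $\vartheta>0$. Rescaling this by (2.2) and (3.4) gives the last inequality in (3.3). ∎

### Proof of Theorem 1

We prove (a) and (b) for every $G$ satisfying (B). By (2.1), this includes $\Delta_p^N$ for $p\ne2$.

(a) Choose $m\in C_c^\infty(\Omega)$ with $\|m-\phi\|_\infty<\delta/3$. By Sard's theorem, the critical values of $m$ on $\mathbb R^n$ form a compact null set. This set contains $0$.

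Choose finitely many disjoint intervals $[a_i,b_i]$ of regular values that fill the range of $m$ up to a set of small measure. The corresponding shells have disjoint compact closures in $\Omega$. Let $H_i$ be the corresponding profiles. If the omitted measure and $\eta$ are small enough, then
$$\Big|t-\sum_i\big(H_i(t)-H_i(0)\big)\Big|<\delta/3\qquad\text{on the range of }m .$$
Apply Proposition 4 in each shell, with $\tau=0$ and with errors whose sum is less than $\delta/3$. This gives pairs $u_i,v_i$. Put
$$u=\sum_iu_i,\qquad v=\sum_i\big(v_i-H_i(0)\big).$$
Both functions vanish where $m=0$, so they belong to $C_c^\infty(\Omega)$. Near each point, at most one summand in each sum is nonconstant. Thus $u,v$ are tame and $G[u]=G[v]$. Take $f=-G[u]$.

(b) Take infinitely many disjoint open balls inside a compact subset of $\Omega$. By (a), the $j$-th ball contains the supports of tame functions $u_j\ne v_j$ with $G[u_j]=G[v_j]$. Multiply each pair by a small positive constant, so that the $C^j$ norms of $u_j$, $v_j$ and $G[u_j]$ are at most $2^{-j}$.

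For every choice of $w_j\in\{u_j,v_j\}$, the sum $w=\sum_jw_j$ is a tame function in $C_c^\infty(\Omega)$, and $G[w]=\sum_jG[u_j]$. Different choices give different functions. ∎

## 4. The classification

**Behaviour of $J$ at the origin.** If $A=\operatorname{sym}DJ$, then
$$\partial_{jk}J_i=\partial_kA_{ij}+\partial_jA_{ik}-\partial_iA_{jk}=O(|\xi|^{\gamma-1}).$$
Fix $\theta$ with $\max\{0,-\gamma\}<\theta<1$. Integration along rays gives $|DJ|\le C|\xi|^{-\theta}$ for $0<|\xi|\le1$. So $J$ extends continuously to $0$. After subtracting a constant,
$$|J(\xi)|\le C|\xi|^{1-\theta}\qquad(|\xi|\le1).\tag{4.1}$$
This argument does not use the positivity of $A$.

### Proof of Theorem 2(i)

We use [CJS, Lemma 1]: if $g\ge0$ is $C^k$ on a compact interval, then $g^{1/k}$ is absolutely continuous and $\|(g^{1/k})'\|_{L^1}^k\le C\|g\|_{C^k}$.

Apply this to $g=(\partial_iu)^2$ on coordinate lines, with $2/k\le1-\theta$. Since $D\partial_iu=0$ almost everywhere on $\{\partial_iu=0\}$, we obtain
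$$|Du|^{-\theta}|D^2u|\,\mathbf 1_{\{Du\ne0\}}\in L^1_{\rm loc}(\Omega).$$
Let $\chi$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. By (4.1), for small $t>0$,
$$\big|\operatorname{div}\big(\chi(|Du|/t)J(Du)\big)-\chi(|Du|/t)G[u]\big|\le C|Du|^{-\theta}|D^2u|\,\mathbf 1_{\{0<|Du|\le2t\}} .$$
Letting $t\to0$ shows that $\operatorname{div}J(Du)=G[u]$ in distributions. The same holds for $v$.

Since $A$ is positive definite and $J$ is continuous, $(J(\xi)-J(\xi'))\cdot(\xi-\xi')>0$ whenever $\xi\ne\xi'$. For $t>0$, test the difference of the two equations with the compactly supported function $(u-v-t)_+$. It follows that this function has zero gradient, so it vanishes. Hence $u\le v$, and by symmetry $u=v$. ∎

### Proof of Theorem 2(ii)

By Section 3, it suffices to show that $G$ is in divergence form if (B) fails. So suppose that $\int G[\varphi]=0$ for every tame $\varphi\in C_c^\infty(\mathbb R^n)$.

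**The Euler–Lagrange equation.** Tameness is preserved by $C^1$-small smooth perturbations supported in a fixed compact subset of $\{D\varphi\ne0\}$. The first variation of $\int G[\varphi]$ therefore vanishes on $\{D\varphi\neq0\}$. Write $A_{ij,k}=\partial A_{ij}/\partial\xi_k$, and sum over repeated indices. We get
$$0=\partial_i\partial_j\big(A_{ij}(D\varphi)\big)-\partial_k\big(A_{ij,k}(D\varphi)\varphi_{ij}\big)=A_{ij,kl}(D\varphi)\,(\varphi_{ik}\varphi_{jl}-\varphi_{ij}\varphi_{kl}).\tag{4.2}$$

Every pair $(\xi,X)$, with $\xi\ne0$ and $X$ symmetric, occurs as $(D\varphi,D^2\varphi)$ at some point for some such $\varphi$. Indeed, a positive multiple of $\varphi_0$ has gradient $\xi$ somewhere. We can then change the Hessian at that point by adding a quadratic polynomial, cut off in a very small ball.

Taking $X=e\otimes e+e'\otimes e'$ in (4.2) gives $R_{ijkl}\,e_ie'_je_ke'_l=0$ for all $e,e'\in\mathbb R^n$, where
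$$R_{ijkl}=A_{ik,jl}+A_{jl,ik}-A_{jk,il}-A_{il,jk}.$$
The tensor $R$ has the algebraic symmetries of a curvature tensor, and all its sectional curvatures vanish. Hence $R=0$. This is the classical Saint-Venant compatibility condition.

**Integration.** Since $R=0$, the one-forms $(A_{ik,j}-A_{jk,i})\,d\xi_k$ are closed. On the universal cover of $\mathbb R^n\setminus\{0\}$ they equal $d\Sigma_{ij}$, with $\Sigma$ antisymmetric. The forms $(A_{ij}+\Sigma_{ij})\,d\xi_j$ are then closed, so they equal $dJ_i$. Thus $A=\operatorname{sym}DJ$ on the cover. For $n\ge3$ the cover is trivial, and we are done.

**The plane.** Let $n=2$, and write $\xi=re^{i\vartheta}$. A field with zero symmetric gradient has the form $s\xi^\perp+c$. Hence
$$J(r,\vartheta+2\pi)-J(r,\vartheta)=s\xi^\perp+c,$$
and $(s,c)$ does not depend on the choice of $J$. For $t>0$, the field $t^{-1-\gamma}J(t\xi)$ is another choice, with constants $(t^{-\gamma}s,t^{-1-\gamma}c)$. Therefore $c=0$, and $s=0$ unless $\gamma=0$.

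If $\gamma=0$, the field $\widetilde J=J-\frac{s}{2\pi}\vartheta\,\xi^\perp$ is single-valued, and
$$A=\operatorname{sym}D\widetilde J+\frac{s}{2\pi}\,\frac{\xi^\perp\otimes\xi^\perp}{|\xi|^2}.$$
As in (4.1), $\widetilde J$ is continuous at $0$. By the divergence theorem, $\operatorname{div}\widetilde J(D\varphi_0)$ has integral zero over $\{1<|x|<2\}$. It follows that
$$0=\int G[\varphi_0]\,dx=-s\int_1^2\sigma(r)\,dr .$$
Thus $s=0$ in all cases, and $J$ is single-valued. This proves (ii).

Finally, $|Du|^{p-2}\Delta_p^Nu=\operatorname{div}(|Du|^{p-2}Du)$. For $\gamma\ne p-2$, (2.1) and Section 3 give non-uniqueness, so case (i) cannot occur. ∎

## 5. Non-convergence of the game values

Here $p>2$, $G=\Delta_p^N$, $\gamma=0$ and $\rho=\omega/\ell$.

### Preliminaries

Define
$$T_\varepsilon z(x)=\frac\alpha2\Big(\sup_{B_\varepsilon(x)}z+\inf_{B_\varepsilon(x)}z\Big)+\frac{\beta}{|B_\varepsilon|}\int_{B_\varepsilon(x)}z .$$

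Suppose that $Z$ is continuous, that $Z\le0$ at all possible exit points, and that
$$T_\varepsilon Z-Z+\kappa f\ge c>0\quad\text{in }\Omega.\tag{5.1}$$
Then $u_\varepsilon^-\ge Z$ in $\Omega$, by the usual martingale argument [PSSW, MPR]. Indeed, let Player I always choose, measurably, a point where $Z$ is within $c$ of its supremum over the ball. Then $Z(x_k)+\kappa\sum_{i<k}f(x_i)$, stopped at the exit time, is a submartingale with bounded increments. The exit time has finite mean, because $\beta>0$ and $\Omega$ is bounded. Optional stopping gives the claim.

For a symmetric matrix $X$, put
$$\underline G(\xi,X)=\operatorname{tr}X+(p-2)\begin{cases}\langle X\xi,\xi\rangle/|\xi|^2,&\xi\ne0,\\[2pt] \min_{|e|\le1}\langle Xe,e\rangle,&\xi=0.\end{cases}$$
This function is uniformly Lipschitz in $X$. It satisfies $\underline G(\xi,X+Y)\ge\underline G(\xi,X)+\operatorname{tr}Y$ for $Y\ge0$.

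For smooth $z$ and every $x$, there is $x'\in\overline B_\varepsilon(x)$ with
$$\frac{T_\varepsilon z(x)-z(x)}{\kappa}\ge\underline G\big(Dz(x'),D^2z(x)\big)-C\varepsilon\sup_{B_\varepsilon(x)}|D^3z|.\tag{5.2}$$
To see this, let $x'=x+\varepsilon e$ minimize $z$ on the closed ball. Either $Dz(x')=0$, or $e=-Dz(x')/|Dz(x')|$. As in [MPR], bound the supremum from below by $z(x-\varepsilon e)$ and apply Taylor's formula.

### Good triples

Assume $x_0=0$ and $\overline B_{2r_0}\subset\Omega\subset B_{R-1}$. Apply Proposition 4 with $m=|x|^2$, $S=\{r_0<|x|<2r_0\}$ and $\tau=1$. Subtract a constant from $v$ so that $u=v=0$ outside $B_{2r_0}$. Then
$$v(0)<0=u(0).$$
With $f_0=-\frac12(G[u]+G[v])$, we have $G[u]+f_0=\rho/2$ and $G[-v]-f_0=\rho/2$.

Call a pair $(U,f)$ **strict** if, for some $\theta>0$,
$$\underline G(\xi,D^2U(x))+f(x)\ge\theta\rho(x)\qquad\text{whenever }x\in S,\ |\xi-DU(x)|\le\theta\omega(x).\tag{5.3}$$
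Call a triple of smooth functions $(U,V,f)$ **good** if it agrees with $(u,v,f_0)$ outside a compact subset of $S$, and both $(U,f)$ and $(-V,-f)$ are strict. By (3.3), every good triple satisfies, in $S$,
$$|D^kU|+|D^kV|\le C_k\,\omega\ell^{1-k}\quad(k\ge1),\qquad|f|\le C\rho.\tag{5.4}$$
The left-hand sides vanish outside $S$.

The triple $(u,v,f_0)$ is good. Indeed, by (3.3),
$$\big|\underline G(\xi,D^2u)-G[u]\big|\le C\min\Big\{1,\frac{|\xi-Du|}{|Du|}\Big\}|D^2u|\le C\vartheta\rho+C_\vartheta\frac{|\xi-Du|}{\ell},$$
and the left-hand side vanishes where $Du=0$. Choose first $\vartheta$ and then $\theta$ small to get (5.3). For $-v$, use $|Dv|\ge c\,\omega$ and $|D^2v|\le C\rho$ instead.

**Lemma 5.** *Let $(U,V,f)$ be good, $k\in\mathbb N$ and $\delta>0$. There are $\varepsilon\in(0,\delta)$, $\delta'>0$ and a good triple $(U',V',f')$ with $\|f'-f\|_{C^k}<\delta$, such that every continuous running payoff $g$ with $\|g-f'\|_\infty\le\delta'$ gives*
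$$u_\varepsilon^-(0)\ge u(0)-\delta .$$
*The same statement holds with the conclusion $u_\varepsilon^+(0)\le v(0)+\delta$ instead.*

*Proof.* We prove the first statement. The second follows by applying the same argument to $(-V,-U,-f)$ and exchanging the players.

Let $t>0$ be small and put $\varepsilon=t^2$. Constants below may depend on the triple, but not on $t$. Let $\rho_t$ be the value of $\rho$ on $\{\ell=t\}$. It tends to zero faster than every power of $t$. Set
$$E_t=\{x\in\mathbb R^n:\ell(x)\le t\},\qquad N_t=\{x:0<\operatorname{dist}(x,E_t)<t/2\}.$$
Note that $E_t$ contains $\mathbb R^n\setminus S$. By (3.1), within distance $t/4$ of $N_t$ we have $\rho\asymp\rho_t$ and $\omega\asymp t\rho_t$. Both $\rho$ and $\rho/\ell$ are increasing functions of $\ell$ near $\ell=0$. So for small $t$ we have $\rho\le\rho_t$ on $E_t$, and $\rho\ge\rho_t$ off $E_t$.

**Step 1: a discrete subsolution outside $N_t$.** Take a cutoff $0\le\chi_t\le1$ that equals $1$ within distance $t/8$ of $E_t$ and vanishes beyond distance $t/4$, with $|D^j\chi_t|\le C_jt^{-j}$. Put
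$$U_t=U+M\rho_t\chi_t\,(|x|^2-R^2),\qquad\mathcal D=\kappa^{-1}(T_\varepsilon U_t-U_t)+f .$$
We estimate $\mathcal D(x)$ for $x\in\Omega$ using (5.2) and (5.4).

- Let $x\in E_t$. On $B_\varepsilon(x)$ we have $\chi_t=1$ and $|f|+|D^2U|+t|D^3U|\le C\rho_t$. Hence $\mathcal D\ge(2nM-C)\rho_t$. Fix $M$ so that this is at least $\rho_t$.
- Let $\operatorname{dist}(x,E_t)\ge t/2$. On $B_\varepsilon(x)$ we have $U_t=U$, $|DU-DU(x)|\le Ct\,\omega(x)$ and $\varepsilon|D^3U|\le Ct\rho(x)$. By (5.3), $\mathcal D\ge\theta\rho(x)/2\ge\theta\rho_t/2$ for small $t$.
- Let $x\in N_t$. The derivative bounds give $\mathcal D\ge-C\rho_tt^{-2}$. Also $|DU_t|\le C\rho_t/t$ on $B_\varepsilon(x)$, so the oscillation of $U_t$ on that ball is at most $Ct\rho_t$.

**Step 2: narrow rewards in $N_t$.** Set
$$\lambda=t^3,\qquad r=t^8,\qquad h=\rho_tt^{-4}.$$
Let $P$ be the set of points of $\lambda\mathbb Z^n$ within distance $\varepsilon$ of $N_t$. Fix $\chi\in C_c^\infty(B_{1/2})$ with $0\le\chi\le1$ and $\chi=1$ on $B_{1/4}$. Define
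$$s(x)=h\sum_{y\in P}\chi\Big(\frac{x-y}{r}\Big),\qquad f'=f+s,\qquad Z=U_t+\kappa s .$$
Then $\|s\|_{C^k}\le C\rho_tt^{-4-8k}$, which tends to zero with $t$.

We have $T_\varepsilon Z\ge T_\varepsilon U_t$ everywhere. If $x\in N_t$, the ball $B_\varepsilon(x)$ contains a point of $P$. Since $\kappa h=\rho_t/(2(n+p))$, the oscillation bound in Step 1 gives, for small $t$,
$$\sup_{B_\varepsilon(x)}Z\ge\sup_{B_\varepsilon(x)}U_t+\tfrac12\kappa h .$$
Therefore, for small $t$,
$$\kappa^{-1}(T_\varepsilon Z-Z)+f'\ \ge\ \mathcal D+\tfrac\alpha4h\,\mathbf 1_{N_t}\ \ge\ 2\delta'\quad\text{in }\Omega,$$
where $2\delta'=\min\{1,\theta/2\}\rho_t$. Also $Z\le0$ on $B_R\setminus\Omega$. So (5.1) holds for every payoff $g$ with $\|g-f'\|_\infty\le\delta'$. For small $t$ this gives
$$u_\varepsilon^-(0)\ge Z(0)=u(0)-MR^2\rho_t\ge u(0)-\delta .$$

**Step 3: restoring goodness.** Since $s\ge0$, the pair $(U,f')$ is strict. Take $U'=U$. To adjust $V$, put
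$$\zeta(x)=r\,\chi(x/\lambda)\sqrt{r^2+|x|^2},\qquad V'=V-h\sum_{y\in P}\zeta(\cdot-y).$$
The summands have disjoint compact supports in $S$, within distance $t/4$ of $N_t$. Direct differentiation gives
$$|D\zeta|\le Cr,\qquad D^2\zeta\ge-C\frac r\lambda I\ \text{ everywhere},\qquad D^2\zeta\ge\tfrac12I\ \text{ on }B_{r/2}.$$
On these supports we thus have $|DV'-DV|\le Chr\le Ct^3\omega$. Since $n\ge2$ and $hr/\lambda=t\rho_t$, we also have, for every $\xi$,
$$\underline G(\xi,-D^2V')\ge\underline G(\xi,-D^2V)+s-Ct\rho .$$
Hence, for small $t$, the pair $(-V',-f')$ is strict, with half the constant of $(-V,-f)$. ∎

### Proof of Theorem 3

Start from $(u,v,f_0)$ and apply the two statements of Lemma 5 alternately. At step $j\ge1$, take $k=j$ and
$$\delta_j=2^{-j}\min\{1,\delta_1',\dots,\delta_{j-1}'\}.$$
This gives payoffs $f_j$, step sizes $\varepsilon_j\to0$ and tolerances $\delta_j'$. The payoffs converge in every $C^k$ to a function $f$ supported in $\overline S$, and $\|f-f_j\|_\infty\le\delta_j'$ for every $j$.

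For the game with running payoff $f$, we conclude that
$$u_{\varepsilon_j}^-(0)\ge u(0)-2^{-j}\quad(j\text{ odd}),\qquad u_{\varepsilon_j}^+(0)\le v(0)+2^{-j}\quad(j\text{ even}).$$
Since $v(0)<u(0)$, the theorem follows. ∎

**Remark.** The right-hand sides in Theorem 1 change sign at infinitely many scales. Our results do not decide uniqueness for real-analytic $f$, or for $f\ge0$ with zeros.
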